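\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
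\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\per}{per}

\begin{document}
\title[Selmer groups at critical adjoint values]{Bloch--Kato Selmer groups at the critical values of adjoint $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r$ be the $p$-adic Galois representation of a regular algebraic, polarizable, cuspidal automorphic representation of $\GL_n$, and assume that $r$ stays irreducible over the $p$-cyclotomic tower. Thorne proved the vanishing of Selmer groups which the Bloch--Kato conjecture predicts for the adjoint $L$-function at $s=0,1$. We prove it at the remaining critical integers, for every $n$ and $p$, apart from the two outermost integers for certain weights with $n$ even. For large $p$ with irreducible residual representation we prove integral vanishing as well. The proof uses new Galois cohomology classes, whose ramification is computed by the Lefschetz operator on the non-tempered cohomology of a unitary Shimura variety.
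\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\textbf{Context.} For a geometric $p$-adic representation $V$ of the Galois group of a number field, the Bloch--Kato conjecture \cite{BK,FPR} predicts that
\begin{equation}\label{eq_BK}
\dim H^1_f(V)-\dim H^0(V)=\operatorname{ord}_{s=0}L(s,V^\vee(1)).
\end{equation}
Let $F$ be an imaginary CM field, and let $\delta$ be the quadratic character of $F/F^+$. Let $\pi$ be a regular algebraic, cuspidal, polarized automorphic representation of $\GL_n(\A_F)$ with $n\geq2$, and let $r=r_{\pi,\iota}$ be its Galois representation, for an isomorphism $\iota:\overline\Q_p\to\C$ (see \cite[\S2.1]{BLGGT}). The polarization extends $\ad r=\End(r)$ to a representation of $G_{F^+}$. The $L$-functions of $\ad r$ and $\ad r\otimes\delta$ are the two Asai $L$-functions of a conjugate self-dual twist of $\pi$.

Write $h_{\tau,1}<\dots<h_{\tau,n}$ for the Hodge--Tate weights of $r$ at $\tau:F\to\overline\Q_p$, and put
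\[
g(\pi)=\min_{\tau,i}\,(h_{\tau,i+1}-h_{\tau,i}),\qquad V_j=\ad r\otimes\delta^{j-1}(j).
\]
The Tate twists of $\ad r$ and $\ad r\otimes\delta$ which are critical in Deligne's sense are exactly
\[
V_j\quad\text{and}\quad V_j^\vee(1)=\ad r\otimes\delta^{j-1}(1-j),\qquad 1\leq j\leq g(\pi).
\]
None of these $2g(\pi)$ critical values is zero. So (\ref{eq_BK}) says that all the corresponding Selmer groups vanish.

For $j=1$ the group $H^1_f(F^+,\ad r)$ is the tangent space of a deformation ring, and can be studied by Taylor--Wiles patching. After work of Allen \cite{All} and Newton--Thorne \cite{NT1}, Thorne \cite{Tho} showed that it vanishes whenever $r|_{G_{F(\zeta_{p^\infty})}}$ is irreducible. A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW} have since treated representations without a polarization, and Khare--Patrikis \cite{KP} have given effective bounds for Hilbert modular forms. All these results concern the untwisted adjoint.

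For $j\geq2$ the Selmer groups no longer describe deformations of $r$. For ordinary modular forms there are Euler systems for the symmetric square, which bound these groups under hypotheses on the Galois image \cite{LZ1,LZ2}; see also \cite{Urb}. We know of no earlier result for general $n$.

\textbf{Results.} Call $j$ \emph{exceptional} if $n$ is even, $j=g(\pi)\geq2$, and $h_{\tau,2i}-h_{\tau,2i-1}=g(\pi)$ for all $\tau$ and all $1\leq i\leq n/2$. There is at most one exceptional integer, and there is none if $n$ is odd.

\begin{introthm}\label{thm_A}
Suppose that $r_{\pi,\iota}|_{G_{F(\zeta_{p^\infty})}}$ is irreducible. If $1\leq j\leq g(\pi)$ and $j$ is not exceptional, then
\[ H^1_f(F^+,V_j)=H^1_f(F^+,V_j^\vee(1))=0. \]
\end{introthm}

The case $j=1$ is Thorne's theorem, and we keep his hypothesis. There is no condition on $p$, on the residual representation, or on $\pi$ at any finite place. The proof gives an annihilator for the Selmer group with divisible coefficients, and this leads to a second result. Let $T_j\subset V_j$ be the lattice coming from a Galois-stable lattice in $r$.

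\begin{introthm}\label{thm_B}
There is a constant $p_0$, depending only on $\pi$, with the following property. Suppose that $p>p_0$ and that $\overline r_{\pi,\iota}|_{G_{F(\zeta_p)}}$ is irreducible. If $2\leq j\leq g(\pi)$ and $j$ is not exceptional, then
\[ H^1_f(F^+,T_j\otimes\Q_p/\Z_p)=H^1_f(F^+,T_j^\vee(1)\otimes\Q_p/\Z_p)=0. \]
\end{introthm}

Over totally real fields we deduce similar statements for symmetric and exterior squares (Theorem \ref{thm_real}). For Hilbert modular forms, all the hypotheses can be verified and no critical value is lost.

\begin{introcor}\label{cor_C}
Let $f$ be a Hilbert newform without CM over a totally real field $K$, with weights $k_\tau\geq2$ of equal parity. Let $m\geq1$ and $1\leq j<\min_\tau k_\tau$. Let $\theta$ be a finite order character of $G_K$ which takes the value $(-1)^{m+j}$ on every complex conjugation. Then for every $p$ and $\iota$, the representation
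\[ V=\Sym^{2m}r_{f,\iota}\otimes(\det r_{f,\iota})^{-m}\otimes\theta\,(j) \]
satisfies $H^1_f(K,V)=H^1_f(K,V^\vee(1))=0$. If $j\geq2$, the corresponding Selmer groups with divisible coefficients vanish for all but finitely many $p$.
\end{introcor}

We do not treat the exceptional integer or the non-critical twists, and we do not compute the orders of the finite Selmer groups.

Here is the idea of the proof. The inequality $j\leq g(\pi)$ says exactly that the Speh parameter $\pi\boxtimes S_j$ has regular infinitesimal character. A twist of it contributes to the cohomology of a compact unitary Shimura variety, of dimension $d$ say. With $k=j-1$, twists of $r$ then occur in degrees $d-k$ and $d+k$, and the $k$-th power of the Lefschetz operator identifies them.

Let $w$ be a place of $F$ of prime norm $\ell\equiv1\bmod p^e$. The Hecke correspondence at $w$ carries a Shimura class $\fS\in H^1(\Z/p^e)$, with Bockstein $\beta\fS\in H^2(\Z/p^e)$. The class $\fS\cup(\beta\fS)^k$ has degree $2k+1$. It therefore defines an extension between the two copies of $r$, that is, a class
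\[ \kappa_w\in H^1(F,\ad r(-k)/p^e). \]
Locally at $w$, the Bockstein is the Chern class of a line bundle. This bundle is torsion on the generic fibre, but on the graph of Frobenius in the special fibre it becomes a power of the Hodge bundle. So the residue of $\kappa_w$ is Frobenius composed with the hard Lefschetz isomorphism. Global duality then kills the Selmer group.

The closest earlier argument is that of Flach \cite{Fl2}, who used modular units on Hecke correspondences and computed residues by the Eichler--Shimura relation. The Shimura class goes back to Mazur \cite{Maz}, and our operators are derived Hecke operators in the sense of Venkatesh \cite{Ven}. Klosin \cite{Klo} used forms on $U(2,2)$ with parameter $\pi\boxtimes S_2$ in the opposite direction, to produce Selmer classes. We use the endoscopic classification for unitary groups \cite{Mok}, whose outstanding ingredients are supplied by the preprints \cite{AGIKMS,HD}.

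\textbf{Organization of this paper.} In \S\ref{sec_p} we prove a local result which controls our classes at $p$. In \S\ref{sec_speh} we descend Speh parameters to a unitary group, and in \S\ref{sec_KS} we locate $r$ in the cohomology of a Kuga--Sato variety. The classes $\kappa_w$ are studied in \S\ref{sec_classes}. The theorems are proved in \S\ref{sec_main}.

\textbf{Notation.} Frobenius elements are geometric, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. We write $E\subset\overline\Q_p$ for a sufficiently large finite extension of $\Q_p$, with ring of integers $\cO$. We put $F_\infty=F(\zeta_{p^\infty})$.

Fix a complex conjugation $c\in G_{F^+}$. The polarization gives a perfect pairing with $\langle r(\sigma)x,r(c\sigma c)y\rangle=\mu_0(\sigma)\langle x,y\rangle$ for a character $\mu_0$, and this pairing is symmetric \cite{BC}. Let $X^*$ denote the adjoint of $X\in\End(r)$. Then $c$ acts on $\ad r$ by $X\mapsto-X^*$, and so on $V_j$ by $X\mapsto X^*$. The local condition $H^1_f$ for $V/T$ is the image of the one for $V$.

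Cohomology of schemes is continuous \'etale cohomology. A bar denotes base change or restriction to an algebraic closure of the ground field. If $Y$ is smooth and proper of pure dimension $D$ over a field $K$, and $\Lambda$ is a Galois module, then $\int_Y:H^{2D+i}(Y,\Lambda(D))\to H^i(K,\Lambda)$ is the trace map.

\section{Orthogonality at $p$}\label{sec_p}

In this section $K$ is a finite extension of $\Q_p$. A \emph{model} is a proper flat $\cO_K$-scheme $\cY$ whose generic fibre $Y$ is smooth. Fix a model $\cY$ with $Y$ projective, and integers $D\geq0$ and $0\leq i\leq2D+1$.

Call a class $\alpha\in H^{i+1}(Y,\Z_p(D+1))$ \emph{negligible} if
\[ \int_Tf^*\alpha\cup\gamma=0\quad\text{in }H^2(K,\Z/p^e(1)) \]
for all choices of the following data:
\begin{itemize}
\item a model $\cT$ of pure relative dimension $D$, and a morphism $f:\cT\to\cY$;
\item an integer $e\geq1$, and an \'etale torsor over $\cT$ under a finite group $\Delta$;
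\item a class $\gamma\in H^{2D+1-i}(\Delta,\Z/p^e)$, pulled back to $T$ using the torsor.
\end{itemize}
A class with coefficients in $E$ is called negligible if it is an $E$-linear combination of negligible classes.

\begin{proposition}\label{prop_negligible}
\begin{enumerate}
\item If $q_1,q_2:\mathcal C\to\cY$ are finite \'etale, then $q_{1*}q_2^*$ preserves negligible classes.
\item Every element of $H^1_e(K,H^i(\overline Y,E(D+1)))$ is the image, in the Hochschild--Serre spectral sequence, of a negligible class in $H^{i+1}(Y,E(D+1))$ which is trivial on $\overline Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), replace $\cT$ by $\cT\times_{\cY,q_1}\mathcal C$ and use the projection formula.

For (2) we may take $E=\Q_p$. Put $s=D+1$. Let
\[ \dR(\cY)=R\Gamma(\cY,L\Omega^\bullet_{\cY/\cO_K}/\Fil^s) \]
be truncated derived de Rham cohomology, so that $H^i(\dR(\cY))[1/p]=H^i_{\dR}(Y)/\Fil^s$.

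We recall Beilinson's period map \cite[\S\S1, 3]{Bei}. The $p$-adic completion $A$ of $L\Omega^\bullet_{\cO_{\overline K}/\cO_K}/\Fil^s$ is an open bounded lattice in $B_{\dR}^+/\Fil^s$. Beilinson sheafifies, for the $h$-topology, the logarithmic derived de Rham cohomology of integral compactifications. His Poincar\'e lemma identifies the result, modulo $\Fil^s$ and $p^e$, with $A/p^e$. He states it over $\overline K$, but the assertion is \'etale local, so it holds over $K$. Mapping the ordinary derived de Rham complex to the logarithmic one, we obtain morphisms
\[ \per:\dR(\cY)\otimes^L\Z/p^e\longrightarrow R\Gamma(Y,A/p^e), \]
functorial in $\cY$ and $e$. After passing to the limit, inverting $p$ and restricting to $\overline Y$, they give the de Rham comparison map modulo $\Fil^s$.

If $\cT'\to\cT$ is an \'etale $\Delta$-torsor, the source and target of $\per$ for $\cT$ are the derived $\Delta$-invariants of those for $\cT'$. Hence $\per$ commutes with cup product by $H^*(\Delta,\Z/p^e)$.

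Now consider the exact sequence of Banach spaces
\[ 0\to\Q_p(s)\to(B^+_{\mathrm{cris}})^{\varphi=p^s}\to B^+_{\dR}/\Fil^s\to0. \]
Take a Galois-stable open bounded lattice in the middle term whose image contains $A$, and intersect it with the preimage of $A$. This gives an extension of $A$ by a module isomorphic to $\Z_p(s)$. Let $\partial$ denote its connecting maps. For $\xi\in H^i(\dR(\cY))$ put
\[ \alpha=\partial\per(\xi)\in H^{i+1}(Y,\Z_p(s)). \]
After inverting $p$, this class is trivial on $\overline Y$. Its image in $H^1(K,H^i(\overline Y,\Q_p(s)))$ is the Bloch--Kato exponential of $\xi$, up to a non-zero constant, because the exponential is the connecting map of the same sequence tensored with $H^i(\overline Y,\Q_p)$. So it suffices to show that $\alpha$ is negligible.

Given $(\cT,f,e,\gamma)$, we have $f^*\alpha\cup\gamma=\pm\partial\per(f^*\xi\cup\gamma)$, where
\[ f^*\xi\cup\gamma\in H^{2D+1}(\dR(\cT)\otimes^L\Z/p^e). \]
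This group is filtered by subquotients of
\[ H^{2D+1-t}\big(\cT,L{\textstyle\bigwedge^t}L_{\cT/\cO_K}\otimes^L\Z/p^e\big),\qquad0\leq t\leq D. \]
These complexes have coherent cohomology in non-positive degrees. The scheme $\cT$ is proper with fibres of dimension $D$, and $2D+1-t>D$. So all these groups vanish.
\end{proof}

\section{Speh parameters}\label{sec_speh}

Until \S\ref{sec_main} we make the following assumptions:
\begin{itemize}
\item $F$ contains an imaginary quadratic field $F_0$, and $F^+\neq\Q$.
\item $\pi$ is conjugate self-dual.
\item $2\leq j\leq g(\pi)$, and $j$ is not exceptional.
\end{itemize}
Fix an embedding $F\subset\C$, and let $v_0$ be the real place of $F^+$ below it. Let $N$ be the odd member of $\{nj,nj+1\}$, and put
\[ k=j-1,\qquad d=N-1. \]
Let $W$ be a Hermitian space over $F$ of signature $(N-1,1)$ at $v_0$ and $(N,0)$ at the other real places. Its unitary group $G$ is anisotropic, and is quasi-split at every finite place.

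Choose a unitary Hecke character $\mu$ of $F$ whose restriction to $\A_{F^+}^\times$ is $\delta^{n-j}$, and put $\pi'=\pi\otimes\mu$. Above a real place $v$, the parameter of $\pi'$ is $\bigoplus_i(z/\bar z)^{s_{v,i}}$ with $s_{v,i}\in k/2+\Z$. The gaps between the $s_{v,i}$ are the gaps between Hodge--Tate weights. In particular $\pi'$ is conjugate self-dual of sign $(-1)^k$, and the $n$ sets
\[ \{s_{v,i}-k/2,\ s_{v,i}-k/2+1,\ \dots,\ s_{v,i}+k/2\}\subset\Z \]
are disjoint. We call them \emph{blocks}. Define an Arthur parameter for $G$ by
\[
\psi=\pi'\boxtimes S_j\quad(N=nj),\qquad\psi=(\pi'\boxtimes S_j)\boxplus\chi\quad(N=nj+1).
\]
Here $\chi$ is a Hecke character trivial on $\A_{F^+}^\times$, of infinity type $(z/\bar z)^{t_v}$, where the integer $t_v$ lies in none of the blocks. We count $\{t_v\}$ as one more block. This use of a character follows Shin \cite{Shi}, and non-exceptionality plays the role of his regularity condition.

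We need the following case of the multiplicity formula. After scaling the Hermitian form, we may view $G$ as a pure inner form of the quasi-split group which is trivial at every finite place.

\begin{theorem}\label{thm_AMF}
For each place $v$ there is a packet $\Pi_v$ of representations $\sigma_v$ of $G(F^+_v)$. Each member has a character $\eta_{\sigma_v}$ of the group $S_\psi$, which has one factor $\{\pm1\}$ for each summand of $\psi$. These data have the following properties.
\begin{enumerate}
\item The part of the automorphic spectrum of $G$ with the Satake parameters of $\psi$ at almost all places is the direct sum of those $\otimes'_v\sigma_v$, $\sigma_v\in\Pi_v$, which satisfy a sign condition. The condition is empty if $N=nj$. If $N=nj+1$, it is
\begin{equation}\label{eq_sign}
\prod_v\eta_{\sigma_v}(-1,1)=\varepsilon(\tfrac12,\pi'\otimes\chi^{-1})^{k}.
\end{equation}
\item If $v$ is finite, some representation occurs in $\Pi_v$ with multiplicity one and trivial character. For almost all $v$ it is unramified.
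\item Let $v$ be real, of signature $(P,Q)$, and let $n_1,n_2,\dots$ be the sizes of the blocks from top to bottom. Then $\Pi_v$ consists of the distinct representations $A_{\mathfrak q}(\lambda)$ with the infinitesimal character of $\psi$ and Levi subgroup $\prod_iU(p_i,q_i)$, where $p_i+q_i=n_i$ and $\sum q_i=Q$. The value of $\eta_{\sigma_v}$ at $s\in S_\psi$ is the product of the signs
\[ (-1)^{n_i(n_1+\dots+n_{i-1})+q_i+n_i(n_i-1)/2} \]
over the blocks on which $s$ is $-1$.
\end{enumerate}
\end{theorem}

For quasi-split groups this is due to Mok \cite{Mok}. The passage to $G$ is \cite[\S2.3]{MR1}, by the method of Ta\"ibi \cite{Tai}; a different approach is in \cite{CZ}. In (2) one takes the member with trivial character of the $L$-packet inside $\Pi_v$ (\cite[Proposition 8.4.1]{Mok}; see also \cite{Moe}). Part (3) is in \cite{AMR,MR2}.

\begin{proposition}\label{prop_descent}
For a suitable choice of $\chi$, there are an irreducible representation $\sigma_f$ of $G(\A_{F^+}^\infty)$, with the Satake parameters of $\psi$ at almost all places, and an irreducible algebraic representation $\xi$ of $(\Res_{F^+/\Q}G)_\C$, with the following properties. Exactly $n$ automorphic representations $\sigma_\infty\otimes\sigma_f$ satisfy
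\[ H^{d-k}(\mathfrak g,K_\infty;\sigma_\infty\otimes\xi)\neq0. \]
Each has multiplicity one, these $n$ cohomology groups are one-dimensional, and their bidegrees are distinct.
\end{proposition}

\begin{proof}
At finite places take the representation in Theorem \ref{thm_AMF}(2). At real places other than $v_0$ the packet has one member. Let $\xi^\vee$ have the infinitesimal character of $\psi$.

At $v_0$, a member of the packet is determined by the block whose factor $U(p_i,q_i)$ contains the exceptional direction of the signature. If this is the block $\{t_{v_0}\}$, we get a discrete series representation, with cohomology only in degree $d$. Otherwise, suppose that the block has $u$ entries of other blocks above it and $u'$ below it. Then $u+u'=N-j=d-k$. By \cite{VZ}, the cohomology in this degree is one-dimensional, of bidegree $(u,u')$ up to a fixed convention on the order. The $n$ blocks of size $j$ give distinct values of $u$.

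If $N=nj$ we are done. If $N=nj+1$, these $n$ members have the same character value at $(-1,1)$, and it remains to arrange (\ref{eq_sign}).

Any infinity type $(t_v)$ is realised by a character $\chi$ which is trivial at all non-split finite places. Indeed, take $\chi(z)=\chi_0(z/\bar z)$ for an automorphic character $\chi_0$ of $U(1)$ with enough ramification allowed at one split place. We use only such $\chi$. Let $m_v$ be the number of blocks above $t_v$.

By Theorem \ref{thm_AMF}(3), the left side of (\ref{eq_sign}) is $(-1)^{j\sum m_v}$ times a sign independent of $\chi$. If $j$ is odd, the right side is $1$. If $j$ is even, compute the root number with an additive character trivial on $\A_{F^+}$. Split places contribute $1$, and non-split finite places contribute factors independent of $\chi$. A real place contributes a fixed sign times $\prod_i\operatorname{sgn}(s_{v,i}-t_v)$ \cite[\S2]{GGP}. In both cases the ratio of the two sides is a fixed sign times $(-1)^{\sum m_v}$.

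So it is enough that $\sum m_v$ can have either parity. We can always take $m_v=0$. If $n$ is odd, we can take $m_v=n$ at one place. If $n$ is even, then since $j$ is not exceptional, at some place there is a gap greater than $j$ with an odd number of blocks above it. We can put $t_v$ in that gap.
\end{proof}

\section{The cohomology of a Kuga--Sato variety}\label{sec_KS}

We use a variant of the Shimura varieties of \cite{RSZ}. The algebra $F_0\times F$, acting on $F_0\oplus W$, gives a PEL datum with group $\Res_{F_0/\Q}\mathbf G_m\times\Res_{F^+/\Q}G$. Choose a product level subgroup which has fixed vectors in $\sigma_f$, and which is contained in the principal congruence subgroup of level $15$ and is neat in each factor.

The Shimura variety $X$ is smooth and projective over $F$, of dimension $d$. It carries a polarized abelian scheme $B=A_0\times A$, where $A_0$ is an elliptic curve with an action of $\cO_{F_0}$ and $A$ has an action of $\cO_F$. Let $\Lie^+B$ be the part of $\Lie B$ on which $F_0$ acts through the structure map. The signature condition says that $\Lie^+B$ is a line bundle contained in $\Lie A$, on which $F$ acts through the structure map. Its dual $\omega$ is ample, since $\omega^N$ is numerically the canonical bundle. We write $L=c_1(\omega)$.

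The representation $W$ of $\Res_{F^+/\Q}G$ is faithful and self-dual. Its local system is $\Hom_{F_0}(V_pA_0,V_pA)$, a summand of $\mathcal H^2(B/X)(1)$. We can therefore choose $m$ such that $\cV_\xi(-m)$ is a direct summand of $\mathcal H^{2m}(Z/X)$, where $Z=B^m$ is the fibre power over $X$ and $\cV_\xi$ is the local system of $\xi$. Put
\[ D=\dim Z,\qquad a=d-k+2m,\qquad b=2D-2k-a. \]
The eigenspaces of fibrewise multiplication by $2$ give a decomposition
\[ H^i(\overline Z)=\bigoplus_sH^{i-s}(\overline X,\mathcal H^s(Z/X)). \]

Let $S$ be a finite set of primes outside which $F$, the PEL datum, the level, $\psi$ and $\sigma_f$ are unramified, and $\sigma_f$ has the Satake parameters of $\psi$. The moduli problem gives smooth proper models $\cZ\to\cX$ over $\cO_F[1/S]$ \cite{Kot,Lan}.

Call a place $w$ of $F$ \emph{good} if its norm is a prime $\ell\notin S$. Then $\ell=uu^c$ splits in $F_0$, where $w\mid u$, and $w^c$ is also good. Over $\cO_{F_v}$ with $v\mid u$, the signature condition shows that $A[v^\infty]$ has dimension one and that the other factors of $B[u^\infty]$ are \'etale.

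Let $w$ be good and $0\leq i\leq N$. Let $p_1:\Gamma_{w,i}\to Z$ be the finite \'etale cover classifying subgroups $C\subset A[w]$ of order $\ell^i$. Let $C^\perp\subset B[u^c]$ be the annihilator of $C$ under the Weil pairing. Pushing all the data forward along the isogeny
\[ B\to B/(C\oplus C^\perp) \]
gives a second finite \'etale map $p_2:\Gamma_{w,i}\to Z$. Put $T_{w,i}=p_{1*}p_2^*$. In the same way, the isogeny $B\to B/B[\ell]$ defines an endomorphism $R_\ell$ of $\cZ$, and $R_\ell^*=T_{w,0}T_{w^c,0}$.

On each summand $H^*(\overline X,\mathcal H^s(Z/X))$ these are the usual Hecke operators. They commute with each other and with $L$, and they are semisimple by Matsushima's formula. Extend $\sigma_f$ trivially to the torus factor. On the $\sigma_f$-part of $H^*(\overline X,\cV_\xi(-m))$, the operator $T_{w,i}$ acts by
\begin{equation}\label{eq_eigenvalues}
\ell^{m+i(N-i)/2}e_i(\psi_w),
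\end{equation}
where $e_i(\psi_w)$ is the $i$-th elementary symmetric function of the Satake parameters. (The opposite convention inverts these parameters. In that case apply \S\ref{sec_speh} to $\pi'^\vee$, which satisfies the same hypotheses.)

\begin{lemma}\label{lem_models}
For every prime $p$, the variety $Z$ has a proper flat model over $\cO_F\otimes\Z_{(p)}$ to which $B$ extends as an abelian scheme. Every $\Gamma_{w,i}$ with $w\nmid p$ extends to a correspondence on this model with both projections finite \'etale.
\end{lemma}

\begin{proof}
There is a finite map from $X$ to the generic fibre of a fine moduli scheme of polarized abelian varieties with level structure prime to $p$. Let $\cX'$ be the normalization of that moduli scheme in $X$. Then $B$ and its endomorphisms extend to $\cX'$.

Since $F^+\neq\Q$, some embedding of $F$ does not occur in $\Lie A$. A non-zero toric part in a semistable reduction of $A$ would contribute every embedding. So all points of $X$ have potentially good reduction, and $\cX'$ is proper. We take $B^m$ over $\cX'$ as the model.

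The scheme of subgroups $C$ is finite \'etale over $\cX'$, hence normal. So the quotient by $C\oplus C^\perp$ defines a second map to $\cX'$. The dual isogeny identifies this map with the first projection of the same construction for $w^c$. It is therefore finite \'etale, and so is the isogeny itself, because $\ell\neq p$.
\end{proof}

Next we describe the reduction at $w$. Let $\mathit\Gamma_{w,i}^{\mathrm{int}}$ be the closure of $\Gamma_{w,i}$ in the scheme of finite flat subgroups of $A[w]$ over $\cZ_{\cO_{F_w}}$. Both $p_1$ and $p_2$ extend to it. It is finite over $\cZ_{\cO_{F_w}}$, because a one-dimensional $\ell$-divisible group over an algebraically closed field has finitely many subgroups of each order. The ordinary locus is dense in the special fibre of $\cX$, so it meets every component of the special fibre of $\mathit\Gamma_{w,i}^{\mathrm{int}}$.

At an ordinary point, $A[w^\infty]$ is an extension of $(\Q_\ell/\Z_\ell)^d$ by $\mu_{\ell^\infty}$. Its Serre--Tate parameters are coordinates on $\cX$. For $i=1$ there are two kinds of branches. On one, $C=\mu_\ell$ and $p_1$ is an isomorphism. On the others, $C$ is \'etale and one extracts an $\ell$-th root of a Serre--Tate coordinate. This proves the following statement.

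\begin{lemma}\label{lem_reduction}
The scheme $\mathit\Gamma^{\mathrm{int}}_{w,1}$ is smooth over $\Z_\ell$ at the generic points of its special fibre. The components on which $C$ is generically connected form the image of the section of $p_1$ given by $C=\ker(\mathrm{Frobenius})\cap A[w]$. On this section $p_2$ is the Frobenius endomorphism $\Phi$ of the special fibre of $\cZ$.
\end{lemma}

For the last sentence, note that $C\oplus C^\perp$ is then the kernel of Frobenius on $B$. We also need the congruence relation, which is well known (compare \cite{Wed}).

\begin{lemma}\label{lem_ES}
Let $w\nmid p$ be good, and put $\Psi=\Frob_wT_{w,0}^{-1}$. On $H^*(\overline Z,\Q_p)$ we have
\[ \sum_{i=0}^N(-1)^i\ell^{i(i-1)/2}T_{w,i}\Psi^{N-i}=0. \]
\end{lemma}

\begin{proof}
We compute with cycles in the special fibre. These are determined by their restriction to the ordinary locus, where $A[w]=\mu_\ell\times\F_\ell^d$ at geometric points. Let $S_i$ be the cycle, with rational coefficients, which sums once over each \'etale subgroup of order $\ell^i$. Put $S_{-1}=S_N=0$.

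An \'etale subgroup of order $\ell^i$ is the specialization of $\ell^i$ subgroups. A subgroup containing $\mu_\ell$ is the specialization of exactly one. Hence $T_{w,i}=\ell^iS_i+S_{i-1}\Psi$, and the sum telescopes.
\end{proof}

We identify the Galois action from this relation, in the spirit of Nekov\'a\v r \cite{Nek}.

\begin{lemma}\label{lem_identify}
Let $\rho,\rho':G_F\to\GL_n(\overline\Q_p)$ be continuous, with $\rho$ irreducible. Suppose that $\rho'$ is de Rham, with $n$ distinct Hodge--Tate weights at some embedding. Suppose also that for every $\sigma$, the characteristic polynomial of $\rho(\sigma)$ annihilates $\rho'(\sigma)$. Then $\rho'\cong\rho$.
\end{lemma}

\begin{proof}
We may assume that $\rho'$ is semisimple. Let $\cG$ be the Zariski closure of the image of $\rho\oplus\rho'$. Choose a maximal torus $H$ and a Borel subgroup containing it in the reductive group $\cG^0$.

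By Sen's theorem, $H$ has $n$ distinct weights on $\rho'$. By hypothesis these are also weights of $\rho$. So $\rho$ and $\rho'$ have isomorphic, multiplicity-free restrictions to $\cG^0$. By Clifford theory,
\[ \rho=\Ind_{\cG_1}^\cG\rho_1,\qquad\rho'=\Ind_{\cG_1}^\cG(\rho_1\otimes\theta), \]
where $\rho_1|_{\cG^0}$ is irreducible and $\theta$ is a character of $\cG_1/\cG^0$.

Let $\lambda$ be the highest weight of $\rho_1$. Choose a rational inner product on $X^*(H)_\Q$ invariant under the normalizer of $H$ in $\cG$. Then $\lambda$ has maximal length among the weights of $\rho$. Let $\nu$ be a cocharacter which is a positive multiple of the dual of $\lambda$. Then $\langle\lambda',\nu\rangle<\langle\lambda,\nu\rangle$ for every other weight $\lambda'$ of $\rho$.

Each coset of $\cG^0$ in $\cG_1$ contains an element $g$ which normalizes $H$ and the Borel subgroup. It fixes $\lambda$ and $\nu$, and acts on the line of weight $\lambda$ in $\rho$ by a scalar $\alpha$. For all $z$, the number $\theta(g)\alpha z^{\langle\lambda,\nu\rangle}$ is an eigenvalue of $\rho'(g\nu(z))$, hence of $\rho(g\nu(z))$. Comparing powers of $z$ gives $\theta(g)=1$.
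\end{proof}

Now fix $(p,\iota)$ such that $r$ is irreducible. Let $\rho$ be the twist of $r$ by the algebraic Hecke character $\mu|\cdot|^{(n-1-a)/2}$, acting on an $\cO$-lattice $M$. The eigenvalues of $\rho(\Frob_w)$ are $\ell^{a/2}$ times the Satake parameters of $\pi'_w$. The multiplier of $\rho$ is a power of $\epsilon$, so
\begin{equation}\label{eq_adjoint}
\rho(c\sigma c)^{-1}=\rho(\sigma)^*\qquad(\sigma\in G_{F_\infty}).
\end{equation}

Choose a good place $w_0\nmid p$, taking the same one for all large $p$. Let $t$ be a polynomial in the $T_{w_0,i}$, with algebraic coefficients, which projects $H^*(Z(\C),\C)$ onto the eigenspace (\ref{eq_eigenvalues}). Let $t'$ be the transposed correspondence. Let $\Sigma$ consist of $S$, $p$ and the prime below $w_0$. From now on we regard $\cZ$ as a scheme over $\cO_F[1/\Sigma]$.

\begin{proposition}\label{prop_xy}
The operator $t$ kills $H^i(\overline Z,E)$ for $i<a$, and $t'$ kills it for $i<b$. There are classes
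\[ x\in H^a(\cZ,M^\vee),\qquad y\in H^b(\cZ,M(D-k)) \]
and a non-zero element $\eta\in\cO$ with the following properties.
\begin{enumerate}
\item After inverting $p$, we have $tx=x$ and $t'y=y$. Also $R_\ell^*\bar x=\ell^{2m}\bar x$ whenever $\ell\notin\Sigma$ is the norm of a good place.
\item $\int_{\overline Z}\bar x\cup\bar y\cup L^k=\eta\cdot\mathrm{id}$ in $M^\vee\otimes M=\End(M)$.
\item If $p$ exceeds a bound independent of $\iota$, then $\eta$ is a unit.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w\nmid p$ be good. The Satake parameters $\alpha_i$ of $\pi'_w$ have absolute value one \cite{Ca1}. By Lemma \ref{lem_ES}, on the eigenspace (\ref{eq_eigenvalues}) the operator $\Frob_w$ is killed by the polynomial with roots
\[ \ell^{a/2+s}\alpha_i\quad(1\leq i\leq n,\ 0\leq s\leq k), \]
together with $\ell^{(a+k)/2}\chi(w)$ if $N=nj+1$. By Deligne's purity theorem, the eigenspace lies in degrees $[a,a+2k]$. This proves the assertion on $t$, and that on $t'$ follows by Poincar\'e duality. In degree $a$ only the roots with $s=0$ have the right weight, since $k\geq1$. So in that degree $\Frob_w$ is killed by the characteristic polynomial of $\rho(\Frob_w)$.

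Put
\[ H=H^{d-k}(\overline X,\mathcal H^{2m}(Z/X)),\qquad H'=H^{d-k}(\overline X,\mathcal H^{2(D-d)-2m}(Z/X)). \]
These are summands of $H^a(\overline Z)$ and $H^b(\overline Z)$. Compose the projector onto $\cV_\xi(-m)$ with an element of the Hecke algebra which projects onto a line in the fixed vectors of $\sigma_f$ and kills the other isotypic parts. This gives an idempotent $\mathbf e$ of $H$. It commutes with $G_F$ and satisfies $t\mathbf e=\mathbf et=\mathbf e$. It is defined on Betti cohomology with coefficients in a number field independent of $(p,\iota)$.

By Proposition \ref{prop_descent} and Matsushima's formula, $\mathbf eH$ has dimension $n$. For $U(N-1,1)$ the dual BGG complex has one term in each degree $u$, and different terms lie in different steps of the Hodge filtration (\cite{Fal}; compare \cite[\S III.2]{HT}). The $n$ distinct bidegrees therefore give $n$ distinct Hodge degrees. By the Hecke-equivariant de Rham comparison theorem \cite{DLLZ}, $\mathbf eH$ has distinct Hodge--Tate weights at $\iota^{-1}|_F$. Good places have density one, so Lemma \ref{lem_identify} applies. It gives $\mathbf eH\cong\rho$.

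By hard Lefschetz on $X$, the pairing $(h,h')\mapsto\int h\cup h'\cup L^k$ is perfect on $H\times H'$. Let $\mathbf e'$ be the adjoint of $\mathbf e$. Then $t'\mathbf e'=\mathbf e'$ and $\mathbf e'H'\cong\rho^\vee(k-D)$. These identifications give Galois-invariant classes $\bar x$ and $\bar y$ with coefficients in $E$, for which the integral in (2) is the identity. The formula for $R_\ell^*\bar x$ follows from (\ref{eq_eigenvalues}).

Consider the Leray spectral sequence of $\cZ\to\Spec\cO_F[1/\Sigma]$ with coefficients in $\rho^\vee$. The operator $t$ fixes $\bar x\in E_2^{0,a}$ and kills the rows below it. So $\bar x$ lifts to a class $x_0$, and $x=t^ax_0$ is a lift fixed by $t$. The same argument applies to $\bar y$. Clearing denominators gives (1) and (2).

Finally, let $p$ be large. Then $H^*(\overline Z,\cO)$ is torsion-free, the coefficients of $t$ are integral, and the projectors onto $\mathbf eH$ and $\mathbf e'H'$ are integral. The pairing between the integral lattices of these two spaces is perfect. All of these are statements about Betti cohomology over a fixed number field. Take $M$ to be the integral lattice in $\mathbf eH$. The argument then works over $\cO$, with $\eta=1$.
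\end{proof}

\section{The Galois cohomology classes}\label{sec_classes}

Keep the notation above, and put $T=\End(M)(j)$ and $V=T[1/p]$. Thus $V=V_j|_{G_F}$.

Let $w$ be a good place of norm $\ell\notin\Sigma$ with $\ell\equiv1\bmod p$. Write $\ell-1=p^ef$ with $p\nmid f$. Choose a generator $\zeta$ of $\mu_{p^e}(\Q_\ell)$. Define $\log:\F_\ell^\times\to\Z/p^e$ by $[z]^f=\zeta^{\log z}$, where $[z]$ is the Teichm\"uller lift.

On $\Gamma_w=\Gamma_{w,1}$ there is an $\F_\ell^\times$-torsor $\operatorname{Isom}(A_0[u],C)$. Pushing it out by $\log$ gives a class $\fS_w\in H^1(\Gamma_w,\Z/p^e)$. Let $\beta$ be the Bockstein map for $\Z/p^e\to\Z/p^{2e}\to\Z/p^e$. We define
\[
\gamma_w=\fS_w\cup(\beta\fS_w)^k,\qquad\kappa_w=\int_{\Gamma_w}p_2^*x\cup p_1^*y\cup\gamma_w.
\]
The integrand has degree $2D+1$ and twist $D-k$. So
\[ \kappa_w\in H^1(F,\End(M)(-k)/p^e)=H^1(F,T^\vee(1)/p^e), \]
where the identification uses the trace pairing.

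For an unramified $G_{\Q_\ell}$-module $\Lambda$ killed by $p^e$, let $\partial:H^1(\Q_\ell,\Lambda)\to\Lambda(-1)$ be the residue map, given by restriction to inertia.

\begin{lemma}\label{lem_residue}
Let $v\mid u$ be a place of $F$, and let $\Lambda$ be a finite unramified $G_{F_v}$-module killed by $p^e$. For $z\in H^{2D-2k}((\cZ\times\cZ)_{\cO_{F_v}},\Lambda(D-k))$, put
\[ I_w(z)=\int_{\Gamma_w}(p_2,p_1)^*z\cup\gamma_w\in H^1(F_v,\Lambda(-k)). \]
If $v\neq w$, then $I_w(z)$ is unramified. If $v=w$, then
\[ \partial I_w(z)\otimes\zeta^{\otimes j}=\pm f^k\int_{\cZ_{\overline\F_\ell}}(\Phi,\mathrm{id})^*z\cup L^k, \]
with a sign independent of $w$ and $z$.
\end{lemma}

\begin{proof}
If $v\neq w$, then $A[w]$ and $A_0[u]$ are \'etale over $\cO_{F_v}$. So $\Gamma_w$ has a smooth proper model to which the whole integrand extends.

Let $v=w$. We may work over the strict henselization $R$ of $\Z_\ell$. There $A_0[u]$ and $\mu_{p^{2e}}$ are constant. Write $\mathit\Gamma$ for the base change of $\mathit\Gamma^{\mathrm{int}}_{w,1}$ to $R$.

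By Oort--Tate theory \cite{OT}, there are a line bundle $\cL$ on $\mathit\Gamma$ and a section $\mathsf a$ of $\cL^{\ell-1}$ such that
\[ C=\{s\in\cL:s^\ell=\mathsf as\}, \]
with $\F_\ell^\times$ acting through Teichm\"uller lifts. The section $\mathsf a$ is a unit where $C$ is \'etale, and is $\ell$ times a unit where $C=\mu_\ell$. Where $\mathsf a=0$ we have $\cL=\Lie C$.

On the generic fibre, the generators of $C$ are the $(\ell-1)$-th roots of $\mathsf a$. So, up to a universal sign, $\fS_w\otimes\zeta$ is the Kummer class $[\cL^f,\mathsf a]\in H^1(\mu_{p^e})$. The sequence $\mu_{p^e}\to\mu_{p^{2e}}\to\mu_{p^e}$ maps to the Kummer sequence, and this shows that
\[ \beta\fS_w\otimes\zeta=\pm f\,c_1(\cL). \]
Consequently
\[
I_w(z)\otimes\zeta^{\otimes j}=\pm f^k\int z_1\cup[\cL^f,\mathsf a],\qquad z_1=(p_2,p_1)^*z\cup c_1(\cL)^k.
\]
The point is that $z_1$ is defined on the integral model: it lies in $H^{2D}(\mathit\Gamma,\Lambda(D))$.

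By proper base change, this group is a sum of copies of $\Lambda$ indexed by the components $Y$ of the special fibre. By Lemma \ref{lem_reduction}, we can choose a section $P_Y\in\mathit\Gamma(R)$ through a smooth ordinary point of each $Y$. Then $z_1=\sum_Y(\int_Yz_1)\,[P_Y]$.

Now $\int[P_Y]\cup[\cL^f,\mathsf a]$ is the Kummer class of $\mathsf a(P_Y)\in R[1/\ell]^\times$. Its residue is the valuation of $\mathsf a(P_Y)$. This is $1$ if $C$ is generically connected on $Y$, and $0$ otherwise. So the residue of $\int z_1\cup[\cL^f,\mathsf a]$ is the integral of $z_1$ over the section of Lemma \ref{lem_reduction}. On that section $p_1=\mathrm{id}$, $p_2=\Phi$, and $\cL=\Lie A[w^\infty]=\omega^{-1}$. This gives the formula.
\end{proof}

\begin{proposition}\label{prop_away_from_p}
The class $\kappa_w$ is unramified away from $w$, $w^c$ and the places above $\Sigma$. Identify $F_w=\Q_\ell=F_{w^c}$. There is a unit $\upsilon\in(\Z/p^e)^\times$ such that
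\[
\partial_w\kappa_w\otimes\zeta^{\otimes j}=\upsilon\eta\,\rho(\Frob_w),\qquad
\partial_{w^c}\kappa_w\otimes\zeta^{\otimes j}=(-1)^j\upsilon\eta\,\rho(\Frob_{w^c})^{-1}.
\]
\end{proposition}

\begin{proof}
Away from $\Sigma$ and $\ell$, the integrand extends to a smooth proper model of $\Gamma_w$. At places above $u$ we apply Lemma \ref{lem_residue} to $z=x\boxtimes y$. The map $\bar x:M\to H^a(\overline Z,\cO)$ is equivariant, and $\Phi^*$ acts on its target as $\Frob_w$. So Proposition \ref{prop_xy}(2) gives
\[ \int\Phi^*\bar x\cup\bar y\cup L^k=\eta\rho(\Frob_w). \]
This is the first formula, with $\upsilon=\pm f^k$.

At places above $u^c$ we pass to the dual isogeny. A point of $\Gamma_{w^c}$ gives a subgroup $C'\subset A[w^c]$ and an isogeny $B\to B'=B/(C'\oplus C'^\perp)$. The $u$-part of the kernel of $B'\to B/B[\ell]$ is $C=B[u]/C'^\perp$, the Cartier dual of $C'$. Pushing the point of $B^m$ forward to $B'^m$ and remembering $C$ defines a finite \'etale map $\vartheta:\Gamma_{w^c}\to\Gamma_w$. Its degree is a power of $\ell$, and
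\[ p_1\vartheta=p_2,\qquad p_2\vartheta=R_\ell\,p_1. \]
The group $A_0'[u]$ is Cartier dual to $A_0[u^c]$. So the lines $\Hom(A_0'[u],C)$ and $\Hom(A_0[u^c],C')$ are dual, and $\vartheta^*\fS_w=-\fS_{w^c}$. Since $\ell\equiv1\bmod p^e$, we get
\[ \kappa_w=(-1)^j\int_{\Gamma_{w^c}}p_1^*R_\ell^*x\cup p_2^*y\cup\gamma_{w^c}. \]

Apply Lemma \ref{lem_residue} with $w^c$ in place of $w$. It shows that $\kappa_w$ is unramified at the places above $u^c$ other than $w^c$. At $w^c$ it gives $(-1)^j\upsilon$ times
\[ \int R_\ell^*\bar x\cup\Phi^*\bar y\cup L^k=\ell^{2m+D-k}\,\eta\,\rho(\Frob_{w^c})^{-1}. \]
Here we used that $\Phi$ has degree $\ell^D$ and that $\Phi^*L=\ell L$. The power of $\ell$ is $1$ modulo $p^e$.
\end{proof}

\begin{proposition}\label{prop_at_p}
Let $v$ be a finite place of $F$. If $v\nmid p$, then $H^1_f(F_v,V)=0$. If $v\mid p$ and $\phi\in H^1_f(F_v,V)$, then some multiple $p^s\phi$ has a lift $\widetilde\phi\in H^1(F_v,T)$ such that $\widetilde\phi\cup\kappa_w=0$ in $H^2(F_v,\cO/p^e(1))$ for every $w$.
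\end{proposition}

\begin{proof}
By \cite{Ca1,Ca2}, the Weil--Deligne representation of $V$ at $v$ is pure of weight $-2j$. So Frobenius has only negative weights on the kernel of the monodromy operator. It follows that $H^1_f(F_v,V)=0$ if $v\nmid p$, and that $H^1_f(F_v,V)=H^1_e(F_v,V)$ if $v\mid p$.

Let $v\mid p$. Put $Y=(Z\times Z)_{F_v}$, with the model given by Lemma \ref{lem_models}, and put $i=a+b$. Consider
\[ \alpha=\tr\big(\phi\cup(x\boxtimes y)\big)\in H^{i+1}(Y,E(D+1)). \]
This class is fixed by $\mathbf t=t\boxtimes t'$ and is trivial on $\overline Y$. Its image in $H^1(F_v,H^i(\overline Y,E(D+1)))$ is the image of $\phi$ under a map of representations, so it lies in $H^1_e$.

By Proposition \ref{prop_negligible}(2), there is a negligible class $\alpha'$ with the same image. Then $\alpha-\alpha'$ comes from $H^2(F_v,H^{i-1}(\overline Y,E(D+1)))$. The operator $\mathbf t$ kills this group, by Proposition \ref{prop_xy} and the K\"unneth formula. Hence $\alpha=\mathbf t\alpha'$. This is negligible by Lemma \ref{lem_models} and Proposition \ref{prop_negligible}(1).

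So some $p^s\phi$ has a lift $\widetilde\phi$ such that $\widetilde\alpha=\tr(\widetilde\phi\cup(x\boxtimes y))$ is an $\cO$-linear combination of negligible integral classes. Now
\[ \widetilde\phi\cup\kappa_w=\pm\int_{\Gamma_w}(p_2,p_1)^*\widetilde\alpha\cup\gamma_w. \]
By Lemma \ref{lem_models}, the correspondence $\Gamma_w$ and the torsor $\operatorname{Isom}(A_0[u],C)$ extend over $\cO_{F_v}$. The class $\gamma_w$ comes from $H^{2k+1}(\F_\ell^\times,\Z/p^e)$, and $2k+1=2D+1-i$. So the integral vanishes.
\end{proof}

We can now state the reciprocity law. Fix a basis of $\Z_p(1)$, so that elements of $V$ are endomorphisms of $M[1/p]$.

\begin{theorem}\label{thm_reciprocity}
Let $\phi$ be a cocycle representing a class in $H^1_f(F,V/T)$. Then for every $\sigma\in G_{F_\infty}$,
\[ \eta\cdot\tr\big(\phi(\sigma)\rho(\sigma)+\phi(c\sigma c)\rho(c\sigma c)^{-1}\big)=0\quad\text{in }E/\cO. \]
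\end{theorem}

\begin{proof}
By Proposition \ref{prop_at_p}, we can choose $s\geq1$ with the following properties. The cocycle $\phi$ takes values in $p^{-s}T/T\cong T/p^s$. With these coefficients, its class is trivial at the places above $\Sigma-\{p\}$. At each $v\mid p$, its class is the reduction of an element of $H^1(F_v,T)$ orthogonal to every $\kappa_w$. The same then holds with any $e\geq s$ in place of $s$.

Choose a finite Galois extension of $F^+$ containing $F$, through which $\phi$, $\rho\bmod p^s$ and $\epsilon\bmod p^s$ factor. By Chebotarev's theorem, there are a good place $w$ not above $\Sigma$ and an embedding $i_w:\overline F\to\overline\Q_\ell$ inducing $w$, such that $\Frob_w$ agrees with $\sigma$ on this extension. Then $p^s\mid\ell-1$, so $e\geq s$.

The sum of the local invariants of $\phi\cup\kappa_w$ is zero. The places above $\Sigma$ contribute nothing, by the choice of $s$. At every other place except $w$ and $w^c$, both classes are unramified.

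At $w$ and $w^c$ the class $\phi$ is unramified. So, up to a universal sign, the local invariant is the pairing of $\phi(\Frob)$ with the residue of $\kappa_w$. At $w^c$ we use the embedding $i_w\circ c$. The Frobenius element then becomes $c\sigma c$. The root of unity $i_w^{-1}(\zeta)$ is replaced by its inverse, which multiplies $\zeta^{\otimes j}$ by $(-1)^j$. This cancels the sign in Proposition \ref{prop_away_from_p}, and the formula follows.
\end{proof}

\section{The main theorems}\label{sec_main}

We return to the setting of the introduction. To begin, we reduce to the assumptions of \S\ref{sec_speh}.

By \cite[Lemma 4.1.4]{CHT}, we can twist $\pi$ to make it conjugate self-dual. This changes neither $V_j$ nor the gaps between Hodge--Tate weights. Next choose a prime $\ell_1\neq p$ at which $F$ and $\pi$ are unramified, and an imaginary quadratic field $F_0$ ramified at $\ell_1$. For Theorem \ref{thm_B} we make one such choice and take $p>\ell_1$.

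The extension $FF_0/F$ is linearly disjoint from the one cut out by $r\oplus\epsilon$. So the base change of $\pi$ to $FF_0$ is cuspidal and satisfies the same hypotheses. Restriction to the new totally real subfield is injective on the Selmer groups in question, provided that $p$ is odd in the case of divisible coefficients. We may therefore replace $F$ by $FF_0$.

\begin{proof}[Proof of Theorem \ref{thm_A}]
We first show that the two Selmer groups have the same dimension. Both $H^0(F^+,V_j)$ and $H^0(F^+,V_j^\vee(1))$ vanish. This follows from weights, except for $V_1^\vee(1)=\ad r$, where it follows from Schur's lemma.

Since $j\leq g(\pi)$, the number $h_{\tau,i}-h_{\tau,i'}-j$ is negative exactly when $i\leq i'$. So $V_j$ has $n(n+1)/2$ negative Hodge--Tate weights at each embedding. Each complex conjugation fixes a subspace of the same dimension, namely the self-adjoint endomorphisms for a symmetric form. The Poitou--Tate formula \cite[II.2.2]{FPR} now gives
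\[ \dim H^1_f(F^+,V_j)=\dim H^1_f(F^+,V_j^\vee(1)). \]
For $j=1$ the right side is zero by \cite{Tho}.

Let $j\geq2$, and let $\phi$ be a cocycle representing a class in $H^1_f(F^+,V_j)$. After changing it by a coboundary we have $\phi(c)=0$, so $\phi(c\sigma c)=\phi(\sigma)^*$. Apply Theorem \ref{thm_reciprocity} to the image of $p^{-s}\phi$ for every $s$, and use (\ref{eq_adjoint}). Since $2\eta\neq0$, we find that
\begin{equation}\label{eq_trace}
\tr(\phi(\sigma)\rho(\sigma))=0\qquad(\sigma\in G_{F_\infty}).
\end{equation}

Let $\tau\in G_F$ lie in the kernel of $\rho\oplus\epsilon$. Then $\phi(\tau\sigma)=\phi(\tau)+\phi(\sigma)$. So (\ref{eq_trace}) gives $\tr(\phi(\tau)\rho(\sigma))=0$ for all $\sigma\in G_{F_\infty}$. These $\rho(\sigma)$ span the matrix algebra, by irreducibility. Hence $\phi(\tau)=0$.

Thus $\phi|_{G_F}$ is inflated from the image of $\rho\oplus\epsilon$. The Lie algebra $\mathfrak h$ of this image is reductive and acts semisimply on $V$. We have $V^{\mathfrak h}=0$, because $V$ has non-zero weight. Therefore $H^1(\mathfrak h,V)=0$, and by Lazard's theorem $\phi|_{G_F}$ is a coboundary. So the class of $\phi$ is zero.
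\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_B}]
Take $p$ so large that $\eta$ is a unit, $p\geq2(n+1)$ and $p-1>j[F:\Q]$. The group $H=\overline\rho(G_{F(\zeta_p)})$ is then adequate \cite{GHTT}. In particular, $H$ has no quotient of order $p$ and $H^1(H,\ad\overline\rho)=0$. It follows that $H=\overline\rho(G_{F_\infty})$, so Theorem \ref{thm_A} applies. The lattice $M$ is unique up to scaling, so $T=T_j$ is stable under $G_{F^+}$.

Suppose that $H^1_f(F^+,V/T)\neq0$. Then some non-zero class is represented by a cocycle $\phi$ with $\phi(c)=0$ and with values in $\overline T=\varpi^{-1}T/T$, where $\varpi$ is a uniformizer of $\cO$. Since $2\eta$ is a unit, Theorem \ref{thm_reciprocity} again gives (\ref{eq_trace}).

As before, $\phi$ vanishes on the kernel of $\overline\rho|_{G_{F_\infty}}$. Since $H^1(H,\ad\overline\rho)=0$, its class is inflated from
\[ H^1(\Gal(F_\infty/F^+),\overline T^{G_{F_\infty}}). \]
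The Galois group here is abelian. The module is the line of scalars, on which $G_F$ acts by the non-trivial character $\overline\epsilon^{\,j}$. So this cohomology group is zero, which is a contradiction.

Both rational Selmer groups vanish. The two groups in the statement are therefore Pontryagin dual to each other, by Flach's generalization of the Cassels--Tate pairing \cite{Fl1}. So the second one vanishes too.
\end{proof}

We finish with totally real fields. Let $\pi$ now be a regular algebraic, cuspidal, polarized automorphic representation of $\GL_n(\A_K)$, where $K$ is totally real. Then $r=r_{\pi,\iota}$ preserves a symmetric or alternating form up to scalars. Write $\End(r)=\mathfrak g^-\oplus\mathfrak g^+$ for the decomposition into skew-adjoint and self-adjoint endomorphisms. These summands are twists of $\Sym^2r$ and $\bigwedge^2r$, in some order. Define $g(\pi)$ and exceptional integers as before.

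\begin{theorem}\label{thm_real}
Let $1\leq j\leq g(\pi)$ be non-exceptional, and fix a sign $\pm$. Let $\theta$ be a finite order character of $G_K$ which takes the value $\pm(-1)^j$ on every complex conjugation, and let $K_\theta$ be the field it cuts out. Suppose that $r|_{G_{K_\theta(\zeta_{p^\infty})}}$ is irreducible. Then $V=\mathfrak g^\pm\otimes\theta(j)$ satisfies
\[ H^1_f(K,V)=H^1_f(K,V^\vee(1))=0. \]
Suppose moreover that $j\geq2$, that $p$ is large in terms of $\pi$ and $\theta$, and that $\overline r|_{G_{K_\theta(\zeta_p)}}$ is irreducible. Then the corresponding Selmer groups with divisible coefficients vanish.
\end{theorem}

\begin{proof}
If $\theta$ is totally odd, put $F=K_\theta$. If it is totally even, let $F$ be the compositum of $K_\theta$ with an imaginary quadratic field chosen as at the start of this section. In both cases $F$ is a CM field abelian over $K$. The base change of $\pi$ to $F$ is cuspidal and satisfies the hypotheses of Theorem \ref{thm_A}, respectively Theorem \ref{thm_B}.

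Its adjoint representation over $F^+$ is $\mathfrak g^-\oplus(\mathfrak g^+\otimes\delta)$. So $V|_{G_{F^+}}$ is a direct summand of $V_j$. Restriction from $K$ to $F^+$ is injective on rational Selmer groups. It is also injective with divisible coefficients if $p\nmid[F^+:K]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_C}]
By \cite{NT2}, the representation $\Sym^{2m}r_{f,\iota}$ comes from a cuspidal automorphic representation $\pi$ of $\GL_{2m+1}(\A_K)$. Its rank is odd, so there is no exceptional integer, and $g(\pi)=\min_\tau k_\tau-1$.

The Zariski closure of the image of $r_{f,\iota}$ contains $\mathrm{SL}_2$. For large $p$, the residual image contains a conjugate of $\mathrm{SL}_2(\F_p)$ \cite{Dim}. Both properties persist over abelian extensions. So the irreducibility hypotheses of Theorem \ref{thm_real} hold.

Finally, $\Sym^{2m}\otimes\det^{-m}$ is a direct summand of $\mathfrak g^\pm$, where $\pm=(-1)^m$. This also holds integrally for large $p$. The corollary now follows from Theorem \ref{thm_real}.
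\end{proof}

\begin{thebibliography}{AGIKMS}

\bibitem[AHTW]{AHTW} L. A'Campo, B. Hevesi, J. A. Thorne and D. Whitmore, \emph{Adjoint Bloch--Kato Selmer groups of regular algebraic automorphic Galois representations}, arXiv:2607.11769.

\bibitem[All]{All} P. B. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).

\bibitem[AMR]{AMR} N. Arancibia, C. M{\oe}glin and D. Renard, \emph{Paquets d'Arthur des groupes classiques et unitaires}, Ann. Fac. Sci. Toulouse Math. 27 (2018).

\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, preprint (2024).

\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

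\bibitem[Bei]{Bei} A. Beilinson, \emph{$p$-adic periods and derived de Rham cohomology}, J. Amer. Math. Soc. 25 (2012).

\bibitem[BC]{BC} J. Bella\"iche and G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).

\bibitem[BK]{BK} S. Bloch and K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[Ca1]{Ca1} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

\bibitem[Ca2]{Ca2} A. Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).

\bibitem[CZ]{CZ} R. Chen and J. Zou, \emph{Arthur's multiplicity formula for even orthogonal and unitary groups}, arXiv:2103.07956.

\bibitem[CHT]{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

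\bibitem[DLLZ]{DLLZ} H. Diao, K.-W. Lan, R. Liu and X. Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).

\bibitem[Dim]{Dim} M. Dimitrov, \emph{Galois representations modulo $p$ and cohomology of Hilbert modular varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).

\bibitem[Fal]{Fal} G. Faltings, \emph{On the cohomology of locally symmetric Hermitian spaces}, Lecture Notes in Math. 1029, Springer, 1983.

\bibitem[Fl1]{Fl1} M. Flach, \emph{A generalisation of the Cassels--Tate pairing}, J. Reine Angew. Math. 412 (1990).

\bibitem[Fl2]{Fl2} M. Flach, \emph{A finiteness theorem for the symmetric square of an elliptic curve}, Invent. Math. 109 (1992).

\bibitem[FPR]{FPR} J.-M. Fontaine and B. Perrin-Riou, \emph{Autour des conjectures de Bloch et Kato}, Proc. Sympos. Pure Math. 55, Part 1 (1994).

\bibitem[GGP]{GGP} W. T. Gan, B. H. Gross and D. Prasad, \emph{Restrictions of representations of classical groups: examples}, Ast\'erisque 346 (2012).

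\bibitem[GHTT]{GHTT} R. Guralnick, F. Herzig, R. Taylor and J. Thorne, \emph{Adequate subgroups}, appendix in J. Inst. Math. Jussieu 11 (2012).

\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[HT]{HT} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151, 2001.

\bibitem[KP]{KP} C. B. Khare and S. Patrikis, \emph{Effective bounds for adjoint Bloch--Kato Selmer groups of Hilbert modular forms}, arXiv:2611.33361.

\bibitem[Klo]{Klo} K. Klosin, \emph{Congruences among modular forms on $\mathrm U(2,2)$ and the Bloch--Kato conjecture}, Ann. Inst. Fourier 59 (2009).

\bibitem[Kot]{Kot} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).

\bibitem[Lan]{Lan} K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton Univ. Press, 2013.

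\bibitem[LZ1]{LZ1} D. Loeffler and S. L. Zerbes, \emph{Iwasawa theory for the symmetric square of a modular form}, J. Reine Angew. Math. 752 (2019).

\bibitem[LZ2]{LZ2} D. Loeffler and S. L. Zerbes, \emph{An Euler system for the adjoint of a modular form}, arXiv:2312.04665.

\bibitem[Maz]{Maz} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).

\bibitem[M{\oe}]{Moe} C. M{\oe}glin, \emph{Multiplicit\'e 1 dans les paquets d'Arthur aux places $p$-adiques}, Clay Math. Proc. 13 (2011).

\bibitem[MR1]{MR1} C. M{\oe}glin and D. Renard, \emph{Sur les paquets d'Arthur des groupes classiques et unitaires non quasi-d\'eploy\'es}, arXiv:1803.07662.

\bibitem[MR2]{MR2} C. M{\oe}glin and D. Renard, \emph{Sur les paquets d'Arthur des groupes unitaires et quelques cons\'equences pour les groupes classiques}, arXiv:1804.06121.

\bibitem[Mok]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

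\bibitem[Nek]{Nek} J. Nekov\'a\v r, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[NT1]{NT1} J. Newton and J. A. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

\bibitem[NT2]{NT2} J. Newton and J. A. Thorne, \emph{Symmetric power functoriality for Hilbert modular forms}, arXiv:2212.03595.

\bibitem[OT]{OT} F. Oort and J. Tate, \emph{Group schemes of prime order}, Ann. Sci. \'Ec. Norm. Sup\'er. 3 (1970).

\bibitem[RSZ]{RSZ} M. Rapoport, B. Smithling and W. Zhang, \emph{Arithmetic diagonal cycles on unitary Shimura varieties}, Compos. Math. 156 (2020).

\bibitem[Shi]{Shi} S. W. Shin, \emph{Galois representations arising from some compact Shimura varieties}, Ann. of Math. 173 (2011).

\bibitem[Ta\"i]{Tai} O. Ta\"ibi, \emph{Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups}, J. Eur. Math. Soc. 21 (2019).

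\bibitem[Tho]{Tho} J. A. Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, arXiv:2207.04925.

\bibitem[Urb]{Urb} E. Urban, \emph{On Euler systems for adjoint Hilbert modular Galois representations}, J. Th\'eor. Nombres Bordeaux 33 (2021).

\bibitem[Ven]{Ven} A. Venkatesh, \emph{Derived Hecke algebra and cohomology of arithmetic groups}, Forum Math. Pi 7 (2019).

\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compos. Math. 53 (1984).

\bibitem[Wed]{Wed} T. Wedhorn, \emph{Congruence relations on some Shimura varieties}, J. Reine Angew. Math. 524 (2000).

\end{thebibliography}
\end{document}
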